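\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eu}{\mathsf{e}}
\newcommand{\gitquo}{/\!/}

\title{Elementary contractions of symplectic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the local analytic structure of elementary divisorial contractions of smooth symplectic fourfolds: every germ is one of eight explicit models. This is the divisorial counterpart of the theorem on small contractions in \cite{WW}. We deduce that there are exactly three germs of local Picard number one, and we prove a conjecture from \cite{AW} on $A_{2n}$ singularities for conical symplectic fourfolds.
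\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Symplectic contractions}\label{sub:facts}
We work over $\C$. A \emph{symplectic contraction}, or a \emph{symplectic resolution} of $X$, is a projective birational morphism $\pi:Y\to X$, where $X$ is normal and $Y$ is smooth with an algebraic symplectic form $\omega$. Throughout, $\dim Y=4$, $E$ is the reduced exceptional divisor, and $\xi_h$ is the Hamiltonian vector field of a function $h$. The contraction is \emph{elementary} if its relative Picard number is one. It is \emph{small} if $E=0$, and \emph{divisorial} otherwise.

Outside a finite subset of $X$, the morphism $\pi$ is analytically the product of $\C^2$ and the minimal resolution of a Du Val singularity \cite{Ka1}. The components of the one-dimensional fibres there are called \emph{essential curves}. The essential curves in a component $D$ of $E$ form an irreducible family, and they are the leaves of the characteristic foliation $\ker\omega|_D$. A surface in $D$ meets the general essential curve of $D$ exactly when it is not isotropic.

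We will use the following facts, in which $X$ is affine.
\begin{enumerate}
\item[(F1)] $H^i(Y,\OO)=0$ for $i>0$. The fibres of $\pi$ are isotropic and have no odd rational cohomology. See \cite{Ka2}.
\item[(F2)] Every complete rational curve in $Y$ moves in a family of dimension at least two. See \cite[Corollary 1.2]{Wi}.
\item[(F3)] A small contraction is locally analytically the contraction of the zero section of $T^*\PP^2$. See \cite[Theorem 1.1]{WW}.
\item[(F4)] The cone of curves of $Y$ is polyhedral, and nef divisors are semiample. An extremal ray is spanned either by an essential curve, or by a line in a Lagrangian plane, in which case it has a Mukai flop. A sequence of flops directed by a divisor terminates. See \cite[Theorem 3.2]{AW} and its proof.
\end{enumerate}

An elementary contraction need not remain elementary over an analytic neighbourhood of a point. We therefore work with a condition that does localize.

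\begin{definition}
A divisorial contraction is \emph{admissible} if $-E$ is $\pi$-ample and $X$ has the same transversal Du Val type along all components of $\pi(E)$.
\end{definition}

Every elementary divisorial contraction is admissible. An essential curve $C$ with $n$ neighbours in its Dynkin diagram has $E\cdot C=n-2$. So an admissible contraction is either \emph{of type $A_1$}, with $-E\cdot C=2$, or \emph{of type $A_2$}, with $-E\cdot C=1$.

\subsection{The models}\label{sub:models}
We also write $A_n$ for the surface $xy=z^{n+1}$. The quotient $\C^4/S_3$ is resolved by the Hilbert scheme of three points in $\C^2$ with centre of mass $0$. Let $G=Q_8\times_{\ZZ/2}D_8$ be the group of order $32$ acting on $\C^2\otimes\C^2$. The quotient $\C^4/G$ has symplectic resolutions by \cite{BS}. One of them, which we call $Y_G$, has a central fibre made of a quintic del Pezzo surface and ten planes, meeting it along its ten lines \cite[Section 5.A]{DW}. Finally, let $X(l_1,l_2,l_3)$ be the affine hypertoric variety \cite{HS} of the vectors $(1,0),(0,1),(1,1)$ taken $l_1,l_2,l_3$ times.

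The table lists eight varieties. We will see that each has a unique admissible resolution, with the indicated central fibre.
\begin{center}
\begin{tabular}{llll}
$X$ & type & central fibre & $b_2$\\ \hline
$A_1\times\C^2$ & $A_1$ & $\PP^1$ & 1\\
$\C^4/S_3$ & $A_1$ & cone over a twisted cubic & 1\\
$A_1\times A_1$ & $A_1$ & $\PP^1\times\PP^1$ & 2\\
$X(2,1,1)$ & $A_1$ & two planes meeting in a point & 2\\
$X(2,2,2)$ & $A_1$ & sextic del Pezzo surface and six planes & 4\\
$\C^4/G$ & $A_1$ & quintic del Pezzo surface and ten planes & 5\\
$A_2\times\C^2$ & $A_2$ & $\PP^1\cup\PP^1$ & 2\\
$A_2\times A_2$ & $A_2$ & $(\PP^1\cup\PP^1)\times(\PP^1\cup\PP^1)$ & 4
\end{tabular}
\end{center}

\subsection{Conical symplectic varieties}
An affine symplectic variety $X$ is \emph{conical of weight $l$} if $\OO(X)$ is non-negatively graded, $\OO(X)_0=\C$, and $\omega$ is homogeneous of degree $l$. The corresponding $\C^*$-action need not be effective. We denote its generator by $\eu$. Kaledin conjectured that every symplectic singularity is conical. After \cite{NO} and \cite{XZ}, this was obtained in the following form in a recent preprint.

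\begin{theorem}[Odaka \cite{Od}]\label{thm:odaka}
The analytic germ of a symplectic singularity is isomorphic to the germ at the vertex of a conical symplectic variety with a weak Calabi--Yau cone metric. The metric has locally bounded potential and is hyperk\"ahler on the smooth locus. The symplectic form is homogeneous for the torus generated by the Reeb field, and it has weight two for the Reeb field.
\end{theorem}

We say that a conical symplectic fourfold is \emph{toric} if it has an effective symplectic action of $(\C^*)^2$ commuting with the conical action. Such an action is Hamiltonian, since it preserves the form $\iota_\eu\omega$.

\begin{theorem}[{Namikawa \cite[Theorem 5.8]{Nam}}]\label{thm:namikawa}
A toric conical symplectic variety with a symplectic resolution is analytically isomorphic to the affine hypertoric variety of a unimodular vector configuration. The isomorphism preserves the vertex.
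\end{theorem}

\subsection{Aim and outline of the paper}
Small contractions of symplectic fourfolds are classified by (F3). Resolutions of isolated singularities in higher dimension are treated in \cite{BF} and \cite{LL}, by means of the conical action. For divisorial contractions, Wierzba described the one-dimensional fibres \cite{Wi}. Andreatta and Wi\'sniewski took up the problem of the fine structure in dimension four \cite{AW}. They described the movable cone and the families of essential curves, and worked out examples, but the germs along two-dimensional fibres remained unclassified.

They also conjectured that monodromy never exchanges the two ends of the diagram along a locus of $A_{2n}$ singularities \cite[Conjecture 4.2]{AW}. Some restriction is needed here. Such monodromy appears in non-local examples \cite{Wi}, and in nilpotent orbit closures of types $E_7$ and $E_8$ \cite{FJLS}. Our main result is as follows.

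\begin{theorem}\label{thm:main}
Let $\pi:Y\to X$ be a symplectic contraction of a fourfold, and let $x\in X$.
\begin{enumerate}
\item Suppose that $\pi$ is admissible, for instance elementary and divisorial, and that $x\in\pi(E)$. Then over an analytic neighbourhood of $x$, the morphism $\pi$ is isomorphic to the admissible resolution of one of the eight models of Section~\ref{sub:models}, with $x$ as the vertex. Conversely, each model has a unique admissible resolution.
\item If $b_2(\pi^{-1}(x))=1$, then the germ of $\pi$ over $x$ is that of $T^*\PP^2$, of $T^*\PP^1\times\C^2$, or of the resolution of $\C^4/S_3$.
\item If $X$ is conical, then the monodromy along every two-dimensional symplectic leaf of transversal type $A_{2n}$ acts trivially on the Dynkin diagram.
\end{enumerate}
\end{theorem}

We do not decide whether every model with $b_2>1$ occurs in a contraction of a fourfold that is globally elementary.

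In Section~\ref{sec:weight} we reduce to cones of weight two. For these, $\OO(X)$ is cut out of the ring of functions on the open Bia{\l}ynicki-Birula cell by finitely many divisorial valuations. In Section~\ref{sec:boundary} we show that these divisors can be studied one at a time, and we give criteria for a Hamiltonian to extend across them. Sections~\ref{sec:point} and~\ref{sec:higher} treat the possible open cells. Theorem~\ref{thm:main} is proved in Section~\ref{sec:end}.

\section{Reduction to weight two}\label{sec:weight}
In this section we replace the germ by a cone and normalize its grading.

\begin{lemma}\label{lem:transport}
An admissible resolution is determined by $X$, also locally analytically, and every automorphism of $X$ lifts to it. If the germ of $X$ at a point of $\pi(E)$ is isomorphic to the germ of a conical symplectic variety at its vertex, then the cone has an admissible resolution.
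\end{lemma}
\begin{proof}
For suitable $m$, the variety $Y$ is the blow-up of $\pi_*\OO(-mE)$. This ideal consists of the functions that vanish to order $m$ along the exceptional curves of the transversal Du Val singularities, so it is intrinsic. The same condition defines a homogeneous ideal on the cone. Its blow-up is an admissible resolution near the vertex, and so everywhere.
\end{proof}

\begin{proposition}\label{prop:weight}
If $\pi$ is admissible and $x\in\pi(E)$, then $(X,x)$ is isomorphic to the germ of a conical symplectic variety which is toric or has weight two.
\end{proposition}
\begin{proof}
We may assume that $X$ is the cone of Theorem~\ref{thm:odaka}. Let $T$ be the torus generated by the Reeb field, and let $\chi$ be the character of $\omega$. If $\dim T\ge3$, then $X$ is toric. In the other cases we use that no $t\ne1$ in $T$ fixes a divisor pointwise. Indeed, its fixed locus in $Y$ is symplectic or isotropic.

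Suppose $\dim T=1$. We argue as in \cite[Section 6.4]{NO} and \cite[Proposition 2.1]{LL}. The variety $X\setminus0$ is an orbifold, so $(X\setminus0)/T$ is a Fano variety with quotient singularities. The cone metric comes from a weak K\"ahler--Einstein metric on it, and such a metric is smooth in orbifold charts \cite{LT}. The link of $X$ is therefore a compact $3$-Sasakian orbifold. Its three Reeb fields are complete, so they integrate to an action of $\Sp(1)$. Hence the Reeb flow is $2\pi$-periodic, and the Reeb field defines an integral grading of weight two.

Suppose $\dim T=2$. Let $K\cong\C^*$ be the identity component of $\ker\chi$, let $h$ be its homogeneous moment map, and put $Q=X\gitquo K$. Since $K$ preserves $\omega$, no component of $Y^K$ attracts or repels an open set. So the general $K$-orbit in $X$ is closed, $\dim Q=3$, and $T/K$ acts effectively on $Q$.

For a general linearization, $Y\gitquo K$ is projective and birational over $Q$, and $h$ makes it a family of symplectic orbifold surfaces. It has rational singularities and trivial canonical sheaf, so its structure sheaf has no higher cohomology. Thus $\OO(Q)/(h)$ is the ring of functions on its zero fibre. It follows that $Q_0=\{h=0\}\subset Q$ is a conical Du Val singularity, possibly smooth.

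If $Q_0$ is smooth or of type $A$, it has a function of character $\chi$ whose Hamiltonian field is semisimple and non-zero. Lift it to an element of $\OO(Q)$ of character $\chi$. The Hamiltonian field of the lift commutes with $T$ and is not locally nilpotent on $\OO(Q)$. So the algebraic group of symplectic automorphisms of $X$ commuting with $T$ has rank two, and $X$ is toric.

Now let $Q_0$ be of type $D$ or $E$. All degrees in $\OO(Q_0)$ are multiples of the degree of its symplectic form, and so the same holds in $\OO(Q)$. Hence $\chi$ is primitive. Grade $\OO(X)$ by a cocharacter of $T$ on which $\chi$ equals $1$. We say that a function has bidegree $(m,d)$ if it has $K$-weight $m$ and degree $d$.

Every $K$-invariant prime divisor of $X$ dominates a divisor of $Q$. This is clear if its general orbit is closed. Otherwise it is attracted or repelled by a surface in $Y^K$. That surface is symplectic, so $\pi$ does not contract it, and $X^K$ embeds in $Q$. The preimage of a prime divisor of $Q$ is reduced, because no $t\neq 1$ fixes a divisor and $dh$ vanishes only on $Y^K$. It is also irreducible, except perhaps for $Q_0$, because $K$ has no fixed points where $h\ne0$.

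Choose a $T$-homogeneous rational function $u$ of $K$-weight one. By the previous paragraph there are $T$-invariant integral divisors $D_\pm$ on $Q$, with $D_++D_-\in\ZZ Q_0$, such that
\[
\OO(X)=\bigoplus_{m\ge0}H^0(Q,mD_+)u^m\oplus\bigoplus_{m>0}H^0(Q,mD_-)u^{-m}.
\]
The threefold $Q$ is a graded hypersurface $x^2=f(y,z,h)$. As in Koll\'ar's construction of flops \cite{Ko}, the involution $x\mapsto-x$ acts by $-1$ on the class group. So it takes $D_+$ to $D_-$, up to the divisor of a homogeneous function.

Consequently there is $k\in\ZZ$ such that the bidegree $(m,d)$ occurs in $\OO(X)$ if and only if $(-m,d+km)$ does. If $(m,d)\ne(0,0)$, the product of two such elements is a non-constant element of $\OO(Q)$ of degree $2d+km$. So $2d+km>0$, and $2d+km$ is a conical grading of weight two.
\end{proof}

\section{Boundary divisors}\label{sec:boundary}
In this section a \emph{conical resolution} means a symplectic resolution $\pi:Y\to X$ of a conical fourfold of weight two. It need not be admissible. The $\C^*$-action lifts to $Y$, and we call $F=\pi^{-1}(0)$ the \emph{core}. Every complete irreducible curve not in $F$ is essential. Flops do not change $Y\setminus F$, and we use the same letter for a divisor and its strict transforms.

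\subsection{The Bia{\l}ynicki-Birula decomposition}
For a component $Z$ of the fixed locus, let $Z^+$ and $Z^-$ be the sets of points converging to $Z$ as $t\to0$ and $t\to\infty$ respectively \cite{BB}. The sets $Z^+$ cover $Y$, and the sets $Z^-$ cover $F$. The tangent weights at $Z$ come in pairs $(a,2-a)$. The number of negative weights is called the \emph{index} of $Z$, and it equals the codimension of $Z^+$.
\begin{enumerate}
\item There is one component $Z_0$ of index zero, the \emph{source}. It is a point, a curve or a surface, with weights $(1,1,1,1)$, $(0,2,1,1)$ or $(0,2,0,2)$ respectively. We write $U=Z_0^+$, and $\rho:U\to Z_0$ for the projection.
\item A component $Z$ of index one is a point with weights $(1,1,-c,c+2)$, or a curve with weights $(0,2,-c,c+2)$, where $c\geq1$. In the second case $Z\cong\PP^1$ by (F1). The closure $H$ of $Z^+$ is called a \emph{boundary divisor}. The set $Z^-$ is the total space of a line bundle $N$ on $Z$.
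\item A component of index two is a point, and $Z^+$ is Lagrangian.
\end{enumerate}
When a boundary divisor $H$ is given, the letters $Z,c,N$ refer to it. We denote by $s$ a homogeneous local equation of $Z^+$. It has degree $-c$.

Fix an ample equivariant line bundle $L$, and take $L=\OO(-E)$ when $\pi$ is admissible. The \emph{level} $\mu(Z)$ is the degree of a homogeneous local generator of $L$ at $Z$. We put $\mu_0=\mu(Z_0)$. If an orbit closure $\Gamma$ with stabilizer of order $c$ runs from $Z'$ to $Z$, then $\mu(Z)-\mu(Z')=c\,L\cdot\Gamma$. In particular,
\begin{equation}\label{eq:level}
\mu(Z)\ge\mu_0+c\quad\text{for $Z$ of index one.}
\end{equation}
The union $Y_{<Z}$ of the attracting sets of level less than $\mu(Z)$ is open. The set $Z^+$ is closed in the open set $Y_{<Z}\cup Z^+$.

The standard filtration of local cohomology gives the following; compare \cite[Section 2]{Te}. Let $\nu$ be the sum of the absolute values of the negative weights at $Z$. Then $H^*_{Z^+}(\OO)$ lies in degrees at least $\nu$, and $H^*_{Z^+}(L)$ lies in degrees at least $\mu(Z)+\nu$. In index one, $H^1_{Z^+}(\OO)_c=H^0(Z,N)$. This is the space of functions of degree $c$ on $Z^-\setminus Z$.

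\begin{lemma}\label{lem:degreeone}
Let $H$ be a boundary divisor with $c=1$ such that $Y\setminus H$ is a conical resolution. Then the restriction map $\OO(Y\setminus H)_1\to H^0(Z,N)$ is surjective.
\end{lemma}
\begin{proof}
The complement of $W=(Y\setminus H)\cup Z^+$ is a union of attracting sets of index two. So $H^1(W,\OO)_1=0$ by (F1). Now use the local cohomology sequence of $Z^+\subset W$.
\end{proof}

\subsection{Removing boundary divisors}
Suppose that a boundary divisor $H$ is exceptional. The field $\xi_s$ has negative degree, so the characteristic leaves of $Z^+$ lie in the affine fibres of $Z^+\to Z$. Hence the general essential curve of $H$ leaves $Z^+$. The points where it does so sweep out a non-isotropic surface. Its general point must lie in $(Z')^+$ for a component $Z'$ of index one and of higher level.

\begin{definition}
In this situation the closure of $(Z')^+$ is called a \emph{cap} of $H$. A boundary divisor is \emph{basic} if it is not a cap.
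\end{definition}

\begin{proposition}\label{prop:remove}
Let $\cS$ be a set of basic divisors, and let $D$ be the union of the other boundary divisors. After flops $Y\dashrightarrow Y'$ with centres in $D$, the open set $Y_\cS=Y'\setminus D$ is a conical resolution of its affinization. It contains $Y\setminus D$ and has the same open cell $U$. Its boundary divisors are the members of $\cS$. None of them is exceptional in $Y_\cS$, so all are basic there.
\end{proposition}
\begin{proof}
Give each component $H$ of $D$ the coefficient $3^{\mu(Z)}$. Let $C$ be a general essential curve of some exceptional divisor. If $C\not\subset D$, then $D\cdot C\ge0$. If $C\subset H\subset D$, then $H\cdot C\ge-2$, and $C$ meets a cap of $H$. The cap lies in $D$ and has higher level, so $D\cdot C>0$.

By (F4), finitely many flops with centres in $D$ make $D$ semiample. Let $Y'\to X'$ be the contraction over $X$ that it defines. Then $Y'\setminus D$ is the preimage of the complement of an ample divisor in $X'$. So it is projective and birational over an affine variety. That variety is conical because $\OO(Y_\cS)\subset\OO(U)$.

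If $H\in\cS$ were exceptional in $Y_\cS$, its general essential curve would miss $D$. Its cap in $Y$ would then belong to $\cS$, which is impossible.
\end{proof}

We abbreviate $Y_{\{H\}}$ to $Y_H$. A divisor that is exceptional in $Y_\cS$ is covered by complete curves, so it is exceptional in $Y$, with the same general essential curves.

\subsection{Examples}
\begin{example}\label{ex:plane}
Let $\C^*$ act on $\PP^2$ with weights $(0,1,1)$, and lift the action to $T^*\PP^2$ with weight two. The source is a point. There is one boundary divisor, for which $Z$ is a line. The functions of degree one are the linear forms on $U=\C^4$ that vanish on the zero section. After the Mukai flop, the source is a line, with weight one normal bundle $\OO(1)\oplus\OO(-1)$, and there is no boundary divisor.
\end{example}

\begin{example}\label{ex:hilb}
Consider the resolution of $\C^4/S_3$ with the scaling action. The source is the point given by the square of the maximal ideal. The only other fixed component is a curve $Z$ with weights $(0,2,-1,3)$. The core is the closure of $Z^-$, and there are no non-zero functions of degree one.
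\end{example}

\begin{example}\label{ex:G}
Consider $Y_G$ with the scaling action. The quintic del Pezzo surface $M$ has a finite automorphism group. So it is fixed pointwise, and it is the source. Both $\Pic Y_G$ and $\Pic M$ have rank five, so there is no boundary divisor. Every curve in the core is numerically a positive multiple of a curve in $M$. Hence a line bundle that is ample on $M$ is ample on $Y_G$.
\end{example}

\subsection{The open cell}
\begin{proposition}\label{prop:cell}
One of the following holds.
\begin{enumerate}
\item $U$ is a symplectic vector space with the scaling action.
\item $U=T^*\PP^1\times\C^2$.
\item $Y_\emptyset$ is the flopped variety of Example~\ref{ex:plane}.
\item $U=T^*M$ for a surface $M$ with $H^1(M,\OO)=H^1(M,T_M)=0$.
\end{enumerate}
In the first two cases, $Y_H\setminus H=U$ for every basic divisor $H$.
\end{proposition}
\begin{proof}
Put $\cA=\rho_*\OO_U$. The Poisson bracket makes $\cA_1$ a symplectic vector bundle on $Z_0$. It also identifies $\cA_2$, an extension of $T_{Z_0}$ by $S^2\cA_1$, with the sheaf of infinitesimal automorphisms of the pair $(Z_0,\cA_1)$. So this pair determines $U$, as in \cite{Ro}. In particular, $U$ is linear if $Z_0$ is a point, and $U=T^*Z_0$ if $Z_0$ is a surface.

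The complement of $U$ in $Y_\emptyset$ consists of attracting sets of index two. So $H^1(Z_0,\cA_d)=0$ for $d\le1$. If $Z_0$ is a curve, it follows that $Z_0=\PP^1$, and that $\cA_1$ is $\OO^2$ or $\OO(1)\oplus\OO(-1)$. This gives (2) and (3). If $Z_0$ is a surface, all weights are even, so the vanishing also holds for $\cA_2=T_{Z_0}$.

In cases (1) and (2) the cell $U$ is proper over its affinization, so it equals $(Y_H)_\emptyset$. This proves the last statement.
\end{proof}

\subsection{Extension of Hamiltonians}
\begin{lemma}\label{lem:extend}
Let $H$ be a boundary divisor, and let $h$ be a regular function of degree two on $Y_{<Z}$. Then $h$ is regular along $H$ in each of the following cases.
\begin{enumerate}
\item $\xi_h$ is tangent to $Z^-\setminus Z$.
\item $\xi_h$ is tangent to a prime divisor $D\ne H$ such that $D\cap Z^+$ has a non-isotropic component $\Sigma$.
\end{enumerate}
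\end{lemma}
\begin{proof}
Suppose not. On an invariant affine neighbourhood of a point $z\in Z$, write $h=g/s^k$ with $k\ge1$ and $g|_{Z^+}\ne0$. Functions on $Z^+$ have non-negative degree, so $\deg g=2-ck$ is $0$ or $1$.

(1) Take $z$ general. Since $Z^-$ is isotropic, $2h=\pm\omega(\xi_h,\eu)$ vanishes on $Z^-\setminus Z$. If $\deg g=0$, then $g(z)\ne0$, a contradiction. If $\deg g=1$, then $\xi_g(z)$ is a non-zero vector of weight one, so it is not tangent to $Z^-$. But $\xi_g=s^k\xi_h$ along $Z^-\setminus Z$, again a contradiction.

(2) Let $z$ be the limit of a general point of $\Sigma$. The regular field $s^{k+1}\xi_h=s\xi_g-kg\xi_s$ is tangent to $D$ and to $Z^+$, hence to $\Sigma$. On $Z^+$ it equals $-kg\xi_s$. As $\Sigma$ is not isotropic, $\xi_s$ is not tangent to $\Sigma$. So $\Sigma$ is a component of the zero set of $g|_{Z^+}$. But $\{s,g\}$ has negative degree and so vanishes on $Z^+$. Thus $\xi_s$ is tangent to that zero set, a contradiction.
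\end{proof}

If a function $h$ of degree two is regular near $Z$, then $\{h,s\}$ has negative degree. So $\xi_h$ is tangent to $H$. Applying Lemma~\ref{lem:extend}(2) to the caps in order of increasing level, we obtain the following.

\begin{corollary}\label{cor:basic}
If $h\in\OO(U)_2$ is regular along all basic divisors, then $h\in\OO(X)$.
\end{corollary}

The next lemma will supply the hypotheses of Lemma~\ref{lem:extend}.

\begin{lemma}\label{lem:dichotomy}
Let $Z$ have index one. Let $D$ be a reduced invariant divisor whose homogeneous local equation at $Z$ has degree at least $c+2$. Then either $D$ is singular along $Z^-$, or a component of $D$ containing $Z^-$ meets $Z^+$ in a non-isotropic surface.
\end{lemma}
\begin{proof}
The equation $g$ vanishes on $Z^-$. The conormal bundle of $Z^-$ has generators of degree at most $c+2$, and functions on $Z^-$ have non-positive degree. So if $dg$ does not vanish along $Z^-$, it spans the cotangent line of degree $c+2$ at a general point $z\in Z$. Then $\{s,g\}(z)\ne0$, and the surface $s=g=0$ is symplectic at $z$.
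\end{proof}

\section{Resolutions whose source is a point}\label{sec:point}
In this section and the next, $X$ is a cone of weight two that has an admissible resolution. We call $X$ \emph{even} if it has a conical grading of weight two in which all degrees are even. We first record what the type says about essential curves.

\begin{lemma}\label{lem:type}
Let $C$ be a general essential curve of a component of $E$.
\begin{enumerate}
\item In type $A_1$, the curve $C$ meets no other component of $E$, and $E$ is smooth outside the core. In type $A_2$, it meets at most one other component, in one point.
\item In type $A_2$, the admissible resolution $Y$ contains no Lagrangian plane. In particular it has no flops, and each $Y_\cS$ is open in $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the local product structure. A Lagrangian plane $P$ lies in $F\subset E$, so a limit of essential curves passes through its general point. In type $A_2$ this limit has $L$-degree one. So it is irreducible and lies in $P$. But $P$ has ample conormal bundle, so all compact curves near $P$ lie in $P$. This is a contradiction.
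\end{proof}

\subsection{Centres of basic divisors}
Until the end of the section, $Y$ is a symplectic resolution of $X$ whose open cell is a vector space $V$. In type $A_1$ we do not require $Y$ to be admissible.

Let $H$ be a basic divisor. In $Y_H$ we have $Z^-\setminus Z\subset V\setminus0$. So $c=1$, and $Z$ is embedded in $\PP(V)$ with $N=\OO(1)|_Z$. We call its image $B$ the \emph{centre} of $H$. If $B$ is a curve, it is Legendrian: the cone over it is Lagrangian. The \emph{contact plane} at $b\in\PP(V)$ is $\PP(b^\perp)$.

\begin{lemma}\label{lem:centres}
The centre $B$ is a point, a line or a twisted cubic.
\begin{enumerate}
\item If $B=\{b\}$, then the hyperplane $b^\perp\subset V$ is exceptional. Its essential curves are the closures of the lines parallel to $b$.
\item Let $B$ be a curve, and let $x$ be a linear form that does not vanish at $b\in B$. Let $(z,u,v)$ be local coordinates on $\PP(V)$ at $b$ such that $B=\{u=v=0\}$ and $dv$ defines the contact planes along $B$. Then
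\[
s=1/x,\qquad z,\qquad p=x^2u,\qquad q=x^3v
\]
are local coordinates on $Y_H$ along the fibre of $Z^+$ over $b$.
\item If $B$ is a line, then $Y_H$ is the variety $T^*\PP^2$ of Example~\ref{ex:plane}. If $B$ is a twisted cubic, then $Y_H$ is the variety of Example~\ref{ex:hilb}.
\end{enumerate}
\end{lemma}
\begin{proof}
If $B$ is a curve, it is smooth and rational, and it is linearly normal by Lemma~\ref{lem:degreeone}. So its degree is at most three. A plane Legendrian curve is a line, so $B$ is not a conic.

(1) For a linear form $x$, the function $sx$ has degree zero. So it is regular along $H$ and constant on $Z^+$. Thus the inclusion $V\subset\PP(V\oplus\C)$ extends to a morphism on $V\cup Z^+$, which sends $Z^+$ to the point $b$ at infinity. Small deformations of the closure of $Z^-$ are therefore lines parallel to $b$. By (F2) they sweep out a divisor. This divisor is exceptional, hence a cone, and its characteristic direction is $b$. So it is $b^\perp$.

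(2) Choose homogeneous local coordinates $(s_0,z_0,p_0,q_0)$ of degrees $(-1,0,2,3)$ at the point $b$ of $Z$. Then $z_0$, $u_0=s_0^2p_0$ and $v_0=s_0^3q_0$ are local coordinates on $\PP(V)$ at $b$. Along the Lagrangian surface $Z^-$ we have $\iota_\eu\omega=\alpha\,dp_0+\beta\,dq_0$. The function $\alpha$ has degree zero and vanishes on $Z$, so $\alpha=0$. Hence $dv_0$ defines the contact planes along $B$. It follows that $v$ is a unit multiple of $v_0$ modulo $(u_0,v_0)^2$. As $s_0x$ is a unit, $(s,z,p,q)$ are coordinates at $b$. By homogeneity they are coordinates along the whole fibre.

(3) By (2), the valuation $\ord_H$ is determined by $B$ and the contact planes along it. So is the ring $\OO(Y_H)=\{\varphi\in\C[V]:\ord_H\varphi\ge0\}$. All Legendrian lines are equivalent under $\Sp(V)$. The contact planes along a Legendrian twisted cubic are its osculating planes. So there is at most one ring of each kind, and the two examples realize them.
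\end{proof}

In particular, distinct basic divisors cannot have the same curve as their centre.

\begin{lemma}\label{lem:two}
Let $H\ne H'$ be basic divisors with centres $B$ and $B'$.
\begin{enumerate}
\item If $B$ is a twisted cubic, then $B'$ is a point of $B$.
\item If $B$ and $B'$ are lines, then they are skew.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $B$ is a curve and $B'\not\subset B$. Apply Proposition~\ref{prop:remove} to $Y_{\{H,H'\}}$. We get a conical resolution in which the complement of $H'$ is $Y_H$. Let $Z'$ and $N'$ refer to this resolution, and put $R=(Z')^-\setminus Z'$. The set $R$ lies in $Y_H$ and is disjoint from its core $F_H$.

Restrict $\ord_{H'}$ to invariant rational functions. Its centre is $R/\C^*$ on $(Y_H\setminus F_H)/\C^*$, and it is $B'$ on $\PP(V)$. These two separated varieties share the open set $\PP(V)\setminus B$. So $R$ agrees generically with the cone over $B'$, and Lemma~\ref{lem:degreeone} shows that
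\[
\OO(Y_H)_1\to H^0(Z',N')
\]
is surjective. The functions of positive degree on $Y_H$ have no common zero on $R$, so $N'$ is semiample. As $Z'$ is a point or $\PP^1$, the target is non-zero. By Example~\ref{ex:hilb}, this proves (1).

In case (2), $Y_H\setminus F_H$ embeds in the affinization of $Y_H$. So $N'$ is ample and has at least two independent sections. Hence the two linear forms that vanish on $B$ are independent on $B'$.
\end{proof}

\subsection{Configurations of centres}
\begin{proposition}\label{prop:point}
Under the assumptions above, $X$ is toric, or even, or isomorphic to $\C^4/S_3$.
\end{proposition}
\begin{proof}
Suppose first that some basic divisor $H$ has a twisted cubic $B$ as its centre. Write the elements of $V$ as cubic polynomials
\[
x\big((\tau+z)^3+u(\tau+z)+v\big)
\]
in a variable $\tau$. These coordinates satisfy the hypotheses of Lemma~\ref{lem:centres}(2). The discriminant hypersurface $D=\{4u^3+27v^2=0\}$ is covered by the lines $t(\tau+a)^3+\lambda(\tau+a)^2$, $t\in\C$. As $t\to\infty$, such a line converges to the point of $Z^+$ with $z=a$, $p=-\lambda^2/3$ and $q=2\lambda^3/27$. So $D$ is exceptional. The characteristic leaves of $Z^+$ are the lines on which $z$ and $p$ are constant, and a general one meets $D$ twice. By Lemma~\ref{lem:type}(1), the divisor $H$ is not exceptional in $Y$.

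Any other centre is a point $b\in B$, by Lemma~\ref{lem:two}. The hyperplane $b^\perp$ meets the general essential curve $C$ of $D$, so the type is $A_2$. Let $C'$ be an essential curve of $b^\perp$. Both $C$ and $C'$ specialize to cycles containing the closure of the line $\C b$. They have $L$-degree one, so both are numerically equivalent to this closure. This contradicts $b^\perp\cdot C>0>b^\perp\cdot C'$. Therefore $H$ is the only basic divisor. Since it is not exceptional, there are no caps. So $Y=Y_H$ and $X\cong\C^4/S_3$.

From now on all centres are points or lines. By Lemma~\ref{lem:type}(2), lines occur only in type $A_1$. By Lemma~\ref{lem:extend}(1), applied in each $Y_H$, and Corollary~\ref{cor:basic}, a quadratic form lies in $\OO(X)$ as soon as its flow preserves every centre. In particular, $X$ is toric if a maximal torus of $\Sp(V)$ preserves every centre.

Given skew Legendrian lines $B_1$ and $B_2$, take Darboux coordinates $x=(x_1,x_2)$ and $y=(y_1,y_2)$ with $B_1=\{y=0\}$ and $B_2=\{x=0\}$. Put $h=x_1y_1+x_2y_2$.

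\textbf{Claim.} Suppose that the flow of $h$ preserves every centre, and that $B_1$ is a centre or contains two point centres. Then $X$ is even.

Indeed, $h\in\OO(X)$, so $\OO(X)$ is a graded subring of $\C[V]$ for $\deg x_i=0$ and $\deg y_i=2$. We must check that $\OO(X)\cap\C[x]=\C$. If $B_1$ is a centre, then a non-constant polynomial in $x$ has a pole along the corresponding divisor. In the other case, an element of $\OO(X)\cap\C[x]$ is invariant under translation in two independent directions, by Lemma~\ref{lem:centres}(1). The claim follows.

Suppose that two lines $B_1,B_2$ are centres, with divisors $H_1,H_2$. They are skew by Lemma~\ref{lem:two}. Lemma~\ref{lem:centres}(2) gives the coordinates
\[
s=1/x_1,\qquad z=x_2/x_1,\qquad p=x_1y_2,\qquad q=x_1h
\]
on $Y_{H_1}$. A general hyperbola $(tx,t^{-1}y)$ in the quadric $h=0$ converges to a point of the surface $s=q=0$ as $t\to\infty$. In the same way it converges in $Y_{H_2}$ as $t\to0$. So functions on $X$ are bounded on it, and the quadric is exceptional.

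A third line centre $B_3$ would give, together with $B_1$, a different exceptional quadric of the form $h=\kappa(y)$. Its closure also contains the surface $s=q=0$, which is impossible in type $A_1$. If $b$ is a point centre, then $b^\perp$ misses the general hyperbola, so $b\in B_1\cup B_2$. Thus the claim applies.

Suppose finally that at most one centre is a line. If two point centres $b,b'$ are not orthogonal, then the essential curves of $b^\perp$ meet $(b')^\perp$. So the type is $A_2$, and there is no line. By Lemma~\ref{lem:type}(1), the remaining centres lie in the symplectic plane $\langle b,b'\rangle^\perp$, and there are at most two of them. Then $X$ is toric.

Otherwise the point centres lie on a Legendrian line $B_1$. Any two parabolic subgroups of $\Sp(V)$ have a maximal torus in common. So if there is at most one point centre, $X$ is toric. If there are at least two, take a maximal torus preserving $B_1$ and the line centre, if there is one. It preserves a Legendrian line $B_2$ skew to $B_1$, and the claim applies.
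\end{proof}

\section{Resolutions whose source is a curve or a surface}\label{sec:higher}
In this section $Y$ is the admissible resolution and $L=\OO(-E)$. If $C$ is an essential curve meeting $U$, then
\begin{equation}\label{eq:degree}
L\cdot C\ge L\cdot\rho_*C,\quad\text{with equality only if }C\subset U.
\end{equation}
Indeed, the limit of the cycles $t\cdot C$ as $t\to0$ contains $\rho_*C$. If $C\not\subset U$, it also contains a point outside $Z_0$.

\subsection{Curves}
\begin{proposition}\label{prop:curve}
If the source is a curve, then $X$ is toric, or even, or isomorphic to $\C^4/S_3$.
\end{proposition}
\begin{proof}
Consider first case (3) of Proposition~\ref{prop:cell}. The type is $A_1$, by Lemma~\ref{lem:type}(2). We use the notation of the proof of Proposition~\ref{prop:remove}, with $\cS=\emptyset$. The variety $Y_\emptyset$ contains no essential curves, so $D\cdot C>0$ for every essential curve $C$. Hence $Y'\to X'$ is small. Perform flops over $X'$ until the negative of an ample class of $Y'$ becomes relatively nef. This replaces $Y_\emptyset$ by its Mukai flop. The source of the new resolution of $X$ is a point, so Proposition~\ref{prop:point} applies.

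Now let $U=T^*\PP^1\times\C^2$, with Darboux coordinates $(z,p,x,y)$ of degrees $(0,2,1,1)$. The divisor $E_0=\{p=0\}$ is exceptional, and all essential curves have the same $L$-degree as $Z_0$. By \eqref{eq:degree}, the function $z$ is constant on the essential curves of every other component of $E\cap U$. So the equations of these components do not involve $p$.

Such an equation cannot involve both $z$ and $(x,y)$. For then the component has a branch $y=\varphi(z)x$ with $\varphi$ non-constant. Its leaves are the parabolas $p=p_0\pm\varphi'(z)x^2/2$, and these meet $E_0$ twice. So the other components are fibres of $\rho$, or are defined by linear forms in $x,y$. By Lemma~\ref{lem:type}(1), after a change of coordinates, $E\cap U$ is $\{p=0\}$ or $\{py=0\}$ in type $A_1$, and it lies in $\{pzxy=0\}$ in type $A_2$. In every case it is preserved by the torus with Hamiltonians $zp$ and $xy$. Let $H$ be a basic divisor.

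In type $A_2$, the cone of curves of $Y_H$ is spanned by essential curves, by (F4) and Lemma~\ref{lem:type}(2). As $H$ has degree one on the orbit closures in $Z^-$, it has positive degree on some essential curve of $Y_H$. So an exceptional divisor meets $H$ in a non-isotropic surface, whose general point lies in $Z^+$. By Lemma~\ref{lem:extend}(2), both $zp$ and $xy$ are regular along $H$. By Corollary~\ref{cor:basic}, $X$ is toric.

In type $A_1$, let $D$ be the closure of $E\cap U$ in $Y_H$, and let $g$ be its equation at a general point of $Z$. Let $\Gamma\subset U$ be the orbit in $Z^-$ ending at that point. Choose a function $\varphi$ of degree $\mu_0$ on $U$ whose divisor is the sum of $D$ and of fibres of $\rho$ disjoint from $\Gamma$. The local cohomology of $L$ along $Y\setminus U$ lies in degrees greater than $\mu_0$, so $\varphi$ extends to a section of $L$ on $Y$. It vanishes on $Y\setminus U$, since all other levels exceed $\mu_0$. Thus $\varphi/g$ vanishes on $H$ but not on $\Gamma$, and so its degree is at most $-c$. Hence $\deg g\ge\mu_0+c\ge c+2$, and Lemma~\ref{lem:dichotomy} applies to $D$.

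If $E\cap U=\{p=0\}$, then $D$ is smooth in $U$. So Lemma~\ref{lem:extend}(2) applies to both Hamiltonians, and $X$ is toric. If $E\cap U=\{py=0\}$, then either Lemma~\ref{lem:extend}(2) applies to $xy$, or $Z^-\setminus Z\subset\{p=y=0\}$. On this surface $\xi_{xy}=\pm\eu$, so Lemma~\ref{lem:extend}(1) applies instead. Thus $xy\in\OO(X)$, and we may regrade $\OO(X)$ by giving $(z,p,x,y)$ the degrees $(0,2,0,2)$. An element of degree zero is a polynomial in $x$ that is constant on the essential curves of $\{y=0\}$. So it is constant, and $X$ is even.
\end{proof}

\subsection{Surfaces}
Let $U=T^*M$. A component of $E\cap U$ whose essential curves are contracted by $\rho$ is the preimage of a curve in $M$. Let $\Delta\subset M$ be the union of these curves. We call the other components \emph{horizontal}. There is at least one, since $M\subset E$. So $M$ is uniruled. By Proposition~\ref{prop:cell} it is rational and rigid, and therefore it is a del Pezzo surface of degree at least five \cite{BC}.

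Let $f$ be the fibre class of a ruling $M\to\PP^1$. Let $D_f\subset U$ be the closure of the union of the conormal bundles of its smooth fibres. These bundles are trivial, so $D_f$ is exceptional, and its general essential curves are lifts of fibres. Its class in $\Pic U=\Pic M$ is $K_M+2f$.

\begin{lemma}\label{lem:web}
Either $E\cap U$ is preserved by a two-dimensional torus of automorphisms of $M$, or $M$ has degree five and $E\cap U$ is the union of the five divisors $D_f$.
\end{lemma}
\begin{proof}
Suppose $M\ne\PP^2$. Every essential curve has $L$-degree $L\cdot f$, for any ruling $f$. We claim that a moving curve in $M$ of $L$-degree at most $L\cdot f$ is a fibre of a ruling. In degree eight this is clear. In smaller degree, every $(-1)$-curve is one of the two components of a fibre. So the type is $A_1$ and $L|_M=-K_M$, and the claim follows from the Hodge index theorem. By \eqref{eq:degree}, the horizontal components are exactly the $D_f$. By Lemma~\ref{lem:type}(1), we have $\Delta\cdot f=0$ in type $A_1$ and $\Delta\cdot f\le1$ in type $A_2$.

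In degree five it follows that $\Delta$ is empty. In degrees six and seven, $\Delta$ is a union of $(-1)$-curves, so it is preserved by the torus of $M$.

If $M$ is the blow-up of $\PP^2$ in one point, with exceptional curve $e$, then $E\cdot e=1+\Delta\cdot e\ge0$, since $\Delta$ is reduced. This contradicts the ampleness of $-E$.

If $M=\PP^1\times\PP^1$, then $\Delta$ has bidegree at most $(1,1)$. It is not an irreducible curve of bidegree $(1,1)$, for the essential curves of $\rho^{-1}(\Delta)$ would then meet both divisors $D_f$. So $\Delta$ is preserved by a two-dimensional torus.

Now let $M=\PP^2$. No essential curve lies in $U$. By \eqref{eq:degree} the type is $A_1$, we have $L|_M=\OO(1)$, and the essential curves of horizontal components project to lines. So a horizontal component is the union of the conormal bundles of the lines parametrized by a curve in the dual plane. If that curve has degree $d_i$, the component has class $\OO(-d_i)$. Thus
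\begin{equation}\label{eq:plane}
\textstyle\sum_i d_i=1+\deg\Delta.
\end{equation}
A characteristic leaf in $U$ projects onto a line of the family minus its focal point. This is the base point if the family is a pencil, and the point of contact with the envelope otherwise. By Lemma~\ref{lem:type}(1), a general line of each family meets $\Delta$ only at its focal point.

If some family is not a pencil, then $\Delta\neq\emptyset$ by \eqref{eq:plane}. So $\Delta$ is the envelope of that family, and it is a conic. There is then no other family, which contradicts \eqref{eq:plane}. Hence there are $r$ pencils, and $\Delta$ consists of $r-1$ distinct lines, each passing through all the base points. So either $r=1$, or $r=2$ and $\Delta$ joins the two base points. Both configurations are preserved by a maximal torus.
\end{proof}

\begin{proposition}\label{prop:surface}
If the source is a surface, then $X$ is toric or isomorphic to $\C^4/G$.
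\end{proposition}
\begin{proof}
All weights are even, so every component $Z$ of index one is a curve. Since $M\subset E$, we have $\mu_0\ge2$. By \eqref{eq:level}, Lemma~\ref{lem:dichotomy} applies to $E$ at every such $Z$.

Suppose that a two-dimensional torus preserves $E\cap U$, and let $h\in\OO(U)_2$ be one of its Hamiltonians. We show by induction on the level that $h$ is regular along each boundary divisor. If $h$ is regular on $Y_{<Z}$, then $\xi_h$ is tangent to every component of $E$ that meets $Y_{<Z}$. If $E$ is singular along $Z^-$, then the surface $Z^-$ is dense in a component of the singular locus. So $\xi_h$ is tangent to it, and Lemma~\ref{lem:extend}(1) applies. Otherwise Lemma~\ref{lem:extend}(2) applies. Thus $X$ is toric.

It remains to treat the quintic surface. By Example~\ref{ex:G}, we have $Y_\emptyset=Y_G$. Suppose that $Y$ has a boundary divisor, and choose one of lowest level, so that $Y_{<Z}\subset Y_G$. By Lemma~\ref{lem:web}, the general essential curves of all components of $E$ meeting $Y_{<Z}$ lie in $U$. So the second alternative in Lemma~\ref{lem:dichotomy} fails, and $E$ is singular along $Z^-$. Hence $Z^-\setminus Z$ lies in the core of $Y_G$. It is therefore open in one of the ten planes.

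That plane meets $M$ along a pointwise fixed line. So a general orbit closure $\Gamma$ in the surface $\overline{Z^-}\subset Y$ lies in the smooth locus of that surface, and has trivial normal bundle there. By (F2), the deformations of $\Gamma$ leave the surface, and so they sweep out an exceptional divisor. This divisor meets $U$, and its general essential curve meets $Z^+$, a contradiction. Therefore $Y=Y_G$.
\end{proof}

\section{Proof of the main theorem}\label{sec:end}

\begin{proof}[Proof of (1) of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:transport} and Proposition~\ref{prop:weight}, we may assume that $X$ is a cone which is toric or has weight two. In the second case we apply Propositions~\ref{prop:point}, \ref{prop:curve} and~\ref{prop:surface}. If $X$ is even, then the source for the even grading is a surface, so Proposition~\ref{prop:surface} applies to that grading. We conclude that $X$ is $\C^4/S_3$, or $\C^4/G$, or toric.

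Let $X$ be toric. A unimodular configuration in $\ZZ^2$ has at most three directions. So by Theorem~\ref{thm:namikawa} we may assume that $X=X(l_1,l_2,l_3)$ with $l_1\ge l_2\ge l_3$ and $l_2\ge1$; see also \cite[Theorem 4.8]{Nag}. The transversal singularities are the $A_{l_i-1}$ with $l_i\ge2$. So the non-zero $l_i$ lie in $\{1,2\}$ in type $A_1$, and in $\{1,3\}$ in type $A_2$. If $l_3=0$, we get the four products in the table.

Suppose $l_3\ge1$. A divisor class is given by an affine arrangement of lines with $l_i$ lines in the $i$-th direction, and the corresponding quotient is smooth exactly when no three lines meet \cite{HS}. The exceptional divisor between two consecutive parallel lines is the difference of the divisors of two half-planes. Summing over these, we find that the lines of a given direction in the arrangement of $-E$ sit at
\[
\{0\},\qquad\{-1,1\},\qquad\{-1,0,1\}
\]
for $l_i=1,2,3$ respectively. The quotient for this arrangement is the ample model of $-E$. So $X$ has an admissible resolution if and only if there is no triple point. In type $A_2$ the origin is a triple point, and $X(2,2,1)$ has the triple point $(1,-1)$. The arrangements for $X(2,1,1)$ and $X(2,2,2)$ have none. Their bounded regions are two triangles in the first case, and a hexagon with six triangles in the second. This gives the central fibres in the table.

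For the converse, only $\C^4/G$ needs a further comment. The five fibre classes on $M$ add up to $-2K_M$. So $E|_M=\sum_f(K_M+2f)=K_M$, and $Y_G$ is admissible by Example~\ref{ex:G}. Uniqueness is part of Lemma~\ref{lem:transport}.
\end{proof}

\begin{proof}[Proof of (2) of Theorem~\ref{thm:main}]
If $x\notin\pi(E)$, use (F3). Otherwise, consider the components of $E$ over a small analytic neighbourhood of $x$. Their intersection matrix with essential curves is non-degenerate, so their classes are independent in $H^2(\pi^{-1}(x),\mathbb{Q})$. Hence there is only one, and $-E$ is ample on $\pi^{-1}(x)$. So $\pi$ is admissible near $x$, and the last column of the table gives the result.
\end{proof}

\begin{proof}[Proof of (3) of Theorem~\ref{thm:main}]
Suppose that the monodromy is non-trivial. Then the two middle curves of the diagram lie in the same prime divisor $D$. We use the reduction explained after \cite[Conjecture 4.2]{AW}: after flops, there is an elementary contraction $Y\to Y_1$ over $X$ with exceptional divisor $D$. It is of type $A_2$.

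By (1), the variety $Y_1$ is locally $A_2\times\C^2$ or $A_2\times A_2$ along the image of $D$. So the normalization $S$ of this image is smooth, and the components of the transversal $A_2$ chains define an \'etale double cover of all of $S$. The cover is connected, because $D$ is irreducible.

On the other hand, $S$ is proper and birational over the normalized closure of the leaf. The latter is a conical symplectic surface \cite{Ka1}, hence a Du Val singularity. So $S$ is simply connected, a contradiction.
\end{proof}

\end{document}
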